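# ALMOST INTEGRABLE CONNECTIONS AND COHERENT SHEAVES

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a smooth hermitian bundle on a compact complex manifold carry a connection whose curvature is bounded in $L^p$, $p>2$, and whose $(0,2)$-curvature is sufficiently small in $L^p$. By means of a local Hermite-Einstein problem for non-integrable connections, the bundle is shown to be isomorphic to a reflexive coherent sheaf over the skeleton of dimension $\lfloor 2p\rfloor$. On a projective manifold its Chern classes $c_k$ with $k\le p$ are therefore algebraic. The conditions $p>2$ and $k\le p$ are both sharp, and the result yields an equivalent form of the Hodge conjecture in every codimension.

## §0. Introduction.

By the theorem of Koszul and Malgrange [KM], a smooth hermitian vector bundle on a complex manifold has a holomorphic structure precisely when it has a unitary connection with $F^{0,2}=0$. The Hitchin-Kobayashi correspondence of Donaldson [Do] and Uhlenbeck and Yau [UY] starts from a solution of this equation and decides when the central curvature $\widehat F=\Lambda F$ can be made constant. It does not say which smooth bundles admit a solution in the first place. On a projective manifold that question contains the Hodge conjecture.

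In their study of a neighbourhood of a polystable bundle, Buchdahl and Schumacher [BuS] found that much of the analysis of the central curvature does not require integrability. Their connections are close to a given integrable one in a strong Sobolev norm. Their concluding remarks draw attention both to the minor role of integrability and to the poor control on degeneration in higher dimensions. In this paper the first of these observations is used to overcome the second, with no integrable connection given in advance.

Let $X$ be a compact connected complex manifold of dimension $n\ge2$ with a hermitian metric. Call a smooth hermitian bundle $E$ *$p$-almost holomorphic* if it has smooth unitary connections $A_j$ with
$$\sup_j\|F(A_j)\|_{L^p}<\infty,\qquad \|F^{0,2}(A_j)\|_{L^p}\to0 .$$
If $X$ is Kähler, Chern-Weil theory and Hölder's inequality show that $c_k(E)$ is then a Hodge class for $k\le p$. The main result shows that in the same range these classes come from a coherent sheaf, and that one sufficiently good connection is enough.

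**Theorem 1.** *Given $X$, a rank $r$, and numbers $p>2$ and $R>0$, there exists $\epsilon>0$ with the following property. Let $E$ be a hermitian bundle of rank $r$ with a unitary connection satisfying*
$$\|F\|_{L^p}\le R,\qquad \|F^{0,2}\|_{L^p}\le\epsilon .$$
*Then there is a reflexive coherent sheaf $\mathcal E$ on $X$, locally free outside an analytic set $S$ of complex codimension greater than $p$, and a smooth triangulation of $X$ whose $\lfloor2p\rfloor$-skeleton $Y$ misses $S$, such that $E|_Y\simeq\mathcal E|_Y$ as topological bundles. In particular, $c_k(E)=c_k(\mathcal E)$ in $H^{2k}(X,\mathbb Z)$ for all $k\le p$.*

The manifold need not be Kähler, and the connection is not required to satisfy any equation. At the scale-invariant exponent $p=n$ curvature can concentrate, but the theorem shows that no topology is lost:

**Theorem 2.** *If $n\ge3$, a smooth bundle on $X$ has a holomorphic structure if and only if it is $n$-almost holomorphic. This is false for $n=2$, and Theorem 1 is false for $p=2$.*

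On a projective manifold Theorem 1 has a stable converse. Call a class in the topological $K$-group $K(X)$ *algebraic* if it is a difference of holomorphic bundles.

**Theorem 3.** *Let $X$ be projective, $p>2$ and $k=\lfloor p\rfloor$. For a smooth bundle $E$, there is a holomorphic bundle $W$ such that $E\oplus W$ is $p$-almost holomorphic if and only if $[E]$ agrees over the $2k$-skeleton with an algebraic class.*

**Theorem 4.** *Let $X$ be projective and $p>2$, and let $\mathcal H^k_p\subseteq H^{2k}(X,\mathbb Q)$ be spanned by the classes $ch_k(E)$ of $p$-almost holomorphic bundles. If $k>p$, then $\mathcal H_p^k=H^{2k}(X,\mathbb Q)$. If $k\le p$, then $\mathcal H^k_p$ is the span of the classes of algebraic cycles.*

Thus the Hodge conjecture in codimension $k$ holds for $X$ if and only if every Hodge class lies in $\mathcal H^k_p$ for some $p>2$ with $p\ge k$. No new case of the conjecture is claimed here.

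For $p>n$, Theorem 1 follows from Uhlenbeck's compactness theorem [U] and the integrability theorem for Sobolev connections; cf. [Bu]. For $p<n$ the curvature bound is supercritical and there is no such compactness. Petrache and Rivière [PeR] study weak limits under an $L^2$ curvature bound in high dimensions, and such limits can be very singular. Păunoiu and Rivière [PaR] treat weakly integrable connections on surfaces. For sequences that solve a Yang-Mills type equation there are the compactness theorems of Tian [Ti] and of Chen and Wentworth [CW], and Hermite-Einstein limits define reflexive sheaves by Bando and Siu [BS]. Tian also remarks that his proof that the blow-up locus is holomorphic needs only a relatively small $(0,2)$-curvature. Lê [Le] studies the functional $\|F^{0,2}\|^2$ with the Hodge conjecture in view. As far as I know, Theorem 1 is new for all $2<p\le n$.

Notation is fixed in §1. Asymptotically holomorphic frames are introduced in §2, and in §3 they are constructed for connections of small energy that nearly satisfy the Hermite-Einstein equations. In §4 it is shown that a complex gauge transformation brings any almost integrable connection locally into this form. The limit sheaf is constructed in §5. It is compared with the original bundle in §6 by an induction on scales, which proves Theorem 1. The remaining theorems are proved in §7, and the paper ends with some remarks.

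## §1. Preliminaries.

Connections are smooth and unitary unless they arise as limits. A frame of a bundle of rank $r$ is regarded as an isomorphism from the trivial bundle $\mathbb C^r$. The symbol $|\cdot|$ denotes the Hilbert-Schmidt norm and $|\cdot|_{op}$ the operator norm. Sobolev spaces are written $L^p_k$, and $\|\cdot\|$ without a subscript is the $L^2$ norm. The ball of radius $\rho$ about $0\in\mathbb C^n$ is $B_\rho$, and $\theta B$ is the ball concentric with $B$ with radius multiplied by $\theta$. Connections on a ball are assumed smooth on its closure.

On $\mathbb C^n$ use the flat Kähler form $\omega$. Put $\Omega=\omega^{n-2}/(n-2)!$, and let $\triangle=2i\Lambda\bar\partial\partial$ be the non-negative Laplacian on functions. For a $2$-form $f$, let $f^-$ be its primitive $(1,1)$-part and let $f^+=f-f^-$. Then
$$*f^-=-f^-\wedge\Omega. \tag{1.1}$$
If $F$ has skew-adjoint values, then $|F^+|^2=2|F^{0,2}|^2+|\widehat F|^2/n$ and
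$$\operatorname{tr}(F\wedge F)\wedge\Omega=\big(|F|^2-4|F^{0,2}|^2-|\widehat F|^2\big)\,dV. \tag{1.2}$$

The *radial frame* centred at $y\in B_1$ is obtained by parallel transport of a unitary basis along segments from $y$. In this frame the connection form is
$$a(x)=\int_0^1t\,\iota_{x-y}F\big(y+t(x-y)\big)\,dt. \tag{1.3}$$
Hence $|a(x)|\le L|F|(x,y)$, where $Lf(x,y)$ is the integral of $f$ over the chord of $B_1$ through $x$ and $y$.

**Lemma 1.1.** *There exist $\beta>2$ and $C$, depending on $n$, such that $\|Lf\|_{L^\beta(B_1\times B_1)}\le C\|f\|_{L^2(B_1)}$.*

**Proof:** Describe two points by the line $\ell$ through them and their positions $s,t$ on it. Then $dx\,dy=c\,|s-t|^{2n-1}ds\,dt\,d\ell$, where $d\ell$ is the invariant measure on lines. Using this formula twice, for $g\ge0$,
$$\iint (Lg)^2\,dx\,dy\le C\int\Big(\int_\ell g\Big)^2d\ell=C'\iint\frac{g(z)g(z')}{|z-z'|^{2n-1}}\,dz\,dz' .$$
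By Young's inequality the right side is at most $C\|g\|^2_{L^\kappa}$ for some $\kappa\in(1,2)$. Take $g=|f|^{2/\kappa}$. Since $|Lf|^{2/\kappa}\le C\,Lg$, the lemma holds with $\beta=4/\kappa$. ∎

Besides standard elliptic theory and Hörmander's $L^2$ estimate, the proof of Theorem 1 uses the following three results.

**(a)** (Uhlenbeck [U].) A connection on a ball in $\mathbb R^4$ with $\|F\|$ sufficiently small has a unitary frame in which $\|a\|_{L^2_1}\le C\|F\|$.

**(b)** (Bando and Siu [BS, Theorem 2].) Let $\Sigma$ be a closed subset of a Kähler $n$-manifold $U$, not necessarily compact, with locally finite $(2n-4)$-dimensional Hausdorff measure. A holomorphic bundle on $U\setminus\Sigma$ that has a hermitian metric with square integrable curvature extends to a reflexive coherent sheaf on $U$.

**(c)** (Shiffman [Sh].) Holomorphic functions extend across closed sets of zero $(2n-2)$-dimensional Hausdorff measure.

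A reflexive sheaf is locally the kernel of a map between free sheaves. So (c) implies that isomorphisms between reflexive sheaves extend uniquely across such sets. The $K$-theory class and the Chern classes of a coherent sheaf are those of Atiyah and Hirzebruch [AH].

## §2. Asymptotically holomorphic frames.

Let $(E_j,A_j)$ be a sequence of hermitian bundles of rank $r$ with connections over an open set $U$, and let $\bar\partial_j$ be the associated semi-connections. The frames to be constructed are not uniformly bounded, and the following definition records the control that is available.

**Definition 2.1.** An *asymptotically holomorphic frame* on $U$ is a sequence of smooth frames $\sigma_j$ of $E_j$ such that
$$\sigma_j^{-1}\bar\partial_j\sigma_j\to0\ \text{ in }L^2_{loc},\qquad |\sigma_j^{\pm1}|_{op}\le e^{u_j},$$
where the $u_j\ge0$ are smooth functions bounded in $L^2_{2,loc}$.

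**Lemma 2.2.** *Let $\sigma_j,\sigma_j'$ be asymptotically holomorphic frames on $U$. Then a subsequence of $t_j=\sigma_j^{-1}\sigma'_j$ converges almost everywhere to a holomorphic map $t:U\to GL(r,\mathbb C)$. If $B\Subset U$ is a coordinate ball with centre $x$, then*
$$\log\big(1+|t(x)|^2\big)\le\log(1+r)+\limsup_j\frac2{\operatorname{vol}B}\int_B(u_j+u_j'). \tag{2.1}$$

**Proof:** It suffices to work in a chart. Put $w_j=u_j+u'_j$ and $f_j=e^{-w_j}t_j$, so that $|f_j|_{op}\le1$. With $\alpha_j=\sigma_j^{-1}\bar\partial_j\sigma_j$ and $\alpha'_j$ defined similarly,
$$\bar\partial f_j=-(\bar\partial w_j)f_j+f_j\alpha_j'-\alpha_jf_j .$$
Hence $f_j$ is bounded in $L^2_{1,loc}$. Along a subsequence, $f_j\to f$ and $w_j\to w$ almost everywhere, and $w_j\to w$ in $L^2_{1,loc}$. Moreover $w\in L^2_{2,loc}$ and $\bar\partial f=-(\bar\partial w)f$. Thus $t_j\to t:=e^wf$ almost everywhere.

On almost every complex line parallel to a coordinate axis, $f$ lies in $L^2_1$ and $w$ lies in $L^2_2\subset C^0$. So $t$ is holomorphic on such a line. The function $\log(1+|t|^2)$ is bounded by $\log(1+r)+2w$ and is therefore locally integrable. It is subharmonic on almost all of these lines, hence subharmonic as a distribution, hence locally bounded. Now $t$ is locally bounded, and Fubini's theorem gives $\bar\partial t=0$. The mean value inequality gives (2.1). The same argument applies to $t_j^{-1}$, so $t$ is invertible. ∎

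The cocycle identity is preserved by almost everywhere convergence. After passage to a diagonal subsequence, any countable collection of asymptotically holomorphic frames therefore defines a holomorphic bundle on the union of their domains.

## §3. Connections of small energy.

The connections in this section have $F^+$ small in $L^2$. Since they satisfy no equation, the monotonicity formula is replaced by a decay estimate. Constants depend only on $n$ and $r$.

**Lemma 3.1.** *Let $f_j$ be matrix-valued $2$-forms bounded in $L^2(B_1)$, with $df_j$ bounded in $L^1$ and $f_j^+\to0$ in $L^2$. Then a subsequence converges in $L^1_{loc}$.*

**Proof:** By (1.1), $d*f_j=-df_j\wedge\Omega+d(*f_j^++f^+_j\wedge\Omega)$. For a cut-off function $\zeta$, it follows that $(d+d^*)(\zeta f_j)$ is the sum of a sequence bounded in $L^1$ and first derivatives of a sequence tending to zero in $L^2$. Convolve with the fundamental solution of $d+d^*$, which is homogeneous of degree $1-2n$. The first part is precompact in $L^1_{loc}$ and the second tends to zero in $L^2$. ∎

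**Proposition 3.2.** *There exists $\epsilon_1>0$ such that every connection on $B_1$ with $\|F\|\le\epsilon_1$ and $\|F^+\|\le\epsilon_1\|F\|$ satisfies*
$$\int_{B_{1/2}}|F|^2\le2^{-2n+1/2}\int_{B_1}|F|^2 .$$

**Proof:** If not, there are counterexamples with $\epsilon_j:=\|F_j\|\to0$ and $\|F_j^+\|=o(\epsilon_j)$. By Lemma 1.1 there are radial frames with $\|a_j\|\le C\epsilon_j$. In these frames put $f_j=F_j/\epsilon_j$. The Bianchi identity gives $df_j=-[a_j,f_j]\to0$ in $L^1$. By Lemma 3.1 it can be assumed that $f_j\to f$ in $L^1_{loc}$ and weakly in $L^2$. Then $df=0$ and $f^+=0$, so $f$ is harmonic by (1.1). Consequently $|f|^2$ is subharmonic and $\int_{B_{1/2}}|f|^2\le2^{-2n}$.

A contradiction follows once it is shown that $\int\chi|f_j|^2\to\int\chi|f|^2$ along a subsequence, for a given $\chi\in C^\infty_c(B_1)$. By (1.2), it suffices to prove that
$$\int\chi\operatorname{tr}(f_j\wedge f_j)\wedge\Omega\to\int\chi\operatorname{tr}(f\wedge f)\wedge\Omega. \tag{3.1}$$
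The form $\Omega$ is the sum of the volume forms of the coordinate $(n-2)$-planes. Fix a corresponding splitting $\mathbb C^n=\mathbb C^2\times\mathbb C^{n-2}$ and set
$$G_j(w)=\int_{\mathbb C^2\times\{w\}}\chi\operatorname{tr}(f_j\wedge f_j).$$
Because $\operatorname{tr}(f_j\wedge f_j)$ is closed, $dG_j$ is the fibre integral of $d\chi\wedge\operatorname{tr}(f_j\wedge f_j)$. Hence $G_j$ is bounded in $L^1_1$; this is the familiar bounded variation of slices of a closed current, cf. [AK]. After passing to a subsequence, $G_j\to G$ in $L^1$ and almost everywhere, and $f_j\to f$ in $L^1_{loc}$ on almost every slice.

The limit $G(w)$ may now be computed along a further subsequence depending on $w$. By Fatou's lemma, for almost every $w$ there is one along which $F_j$ and $a_j$ are $O(\epsilon_j)$ in $L^2$ on the slice. By (a), there are unitary gauge transformations $g_j$ on the slice taking $a_j$ to $\epsilon_jb_j$, with $b_j$ bounded in $L^2_1$. Since $dg_j\to0$ in $L^2$, after adjusting by a constant it can be assumed that $g_j\to1$ almost everywhere. It can also be assumed that $b_j\to b$ weakly in $L^2_1$ and strongly in $L^3$.

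The identity $db_j+\epsilon_jb_j\wedge b_j=g_j^{-1}f_jg_j$ shows that $db=f$ on the slice. Therefore
$$G_j(w)=-\int d\chi\wedge\operatorname{tr}\big(b_j\wedge db_j+\tfrac23\epsilon_jb_j\wedge b_j\wedge b_j\big)\ \to\ -\int d\chi\wedge\operatorname{tr}(b\wedge db)=\int\chi\operatorname{tr}(f\wedge f).$$
Integrating in $w$ and summing over the splittings gives (3.1). ∎

**Proposition 3.3.** *There exists $\eta_1>0$ with the following property. Let $A_j$ be connections on $B_1$ with $\limsup\|F_j\|\le\eta_1$ and $\|F_j^+\|\to0$. Then a subsequence has frames $\sigma_j$ on $B_{1/4}$ such that*
$$|\sigma_j^{\pm1}|_{op}\le2,\qquad\sigma_j^{-1}\bar\partial_j\sigma_j\to0\ \text{ in }L^2,$$
*and such that $h=\sigma_j^*\sigma_j$ is independent of $j$. The curvature of $h$, as a metric on the trivial holomorphic bundle, satisfies $\int\chi|F_h|_h^2\le\liminf\int\chi|F_j|^2$ for every non-negative $\chi\in C_c(B_{1/4})$.*

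**Proof:** Write $\eta=\eta_1$ and $m(x,\rho)=\limsup\int_{B(x,\rho)}|F_j|^2$ for $x\in B_{1/2}$ and $\rho\le1/2$. If $\rho^{4-2n}m(x,\rho)<\epsilon_1^2$, then
$$m(x,\rho/2)\le2^{-2n+1/2}\,m(x,\rho).$$
Indeed, if the left side is positive, Proposition 3.2 applies after rescaling to all late terms of a subsequence realising it. The smallness condition is then inherited at radius $\rho/2$. So for small $\eta$,
$$m(x,\rho)\le C\eta^2\rho^{2n-1/2}. \tag{3.2}$$

By Lemma 1.1 and Fatou's lemma, there are a point $y\in B_{1/8}$ and a subsequence for which $L|F_j|(\cdot,y)$ is bounded in $L^\beta$. Use the radial frames $e_j$ centred at $y$. Then $a_j$ is bounded in $L^\beta$, and $dF_j=-[a_j,F_j]$ is bounded in $L^1$. By Lemma 3.1 it can be assumed that $F_j\to\Phi$ in $L^1_{loc}$ and weakly in $L^2$.

The part $t\le\tau$ of the integral (1.3) is bounded by $\tau L|F_j|(x,y)$, and the remaining part converges in $L^1_{loc}$. Hence $a_j$ converges in $L^1_{loc}$ to the form $a$ obtained from $\Phi$ by (1.3). Since $\beta>2$, it converges in $L^2_{loc}$. Passing to the limit gives
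$$\Phi=da+a\wedge a,\qquad \Phi^+=0,\qquad d\Phi=-[a,\Phi],\qquad d*\Phi=[a,\Phi]\wedge\Omega. \tag{3.3}$$

By (3.2), $\|\Phi\|_{L^2(B(x,\rho))}\le C\eta\rho^{n-1/4}$. By (1.3) and Minkowski's inequality the same bound holds for $a$. Thus
$$\int_{B(x,\rho)}|(d+d^*)\Phi|\le C\eta^2\rho^{2n-1/2}.$$
Summing over dyadic radii shows that $|(d+d^*)\Phi|$ has locally bounded convolution with $|x|^{1-2n}$. So $|\Phi|\le C\eta$ on $B_{2/5}$, and (1.3) gives the same bound for $a$. Now (3.3) shows that $\Phi$ is Hölder continuous. Alternate use of (1.3) and Schauder estimates shows that $a$ is smooth near $\overline B_{1/3}$, with $\|a\|_{C^1(B_{1/3})}\le C\eta$.

The connection $d+a$ is integrable. For small $\eta$, Hörmander's estimate on $B_{1/3}$ with weight $e^{-|z|^2}$ solves $\bar\partial\xi+a^{0,1}\xi=a^{0,1}$ with $\|\xi\|\le C\eta$. Interior estimates give $|\xi|\le C\eta\le1/2$ on $B_{1/4}$. Put $g=1-\xi$ and $\sigma_j=e_jg$. Then
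$$\sigma_j^{-1}\bar\partial_j\sigma_j=g^{-1}(a_j-a)^{0,1}g\to0 .$$
Finally $h=g^*g$ and $|F_h|_h=|\Phi|$, so the last assertion follows from weak lower semicontinuity. ∎

## §4. Removing the central curvature.

A self-adjoint endomorphism $s$ acts on a connection $d_A=\partial+\bar\partial$ by
$$e^s\cdot A=e^{-s}\circ\partial\circ e^{s}+e^{s}\circ\bar\partial\circ e^{-s}.$$
This conjugates $F^{0,2}$ by $e^s$. A pointwise bound on $s$ is therefore needed if $F^{0,2}$ is to remain small.

Let $A_t=e^{ts}\cdot A$, with operators $d_t=\partial_t+\bar\partial_t$ and curvature $F_t$. Then $\dot A_t=\partial_ts-\bar\partial_ts$ and $\dot F_t=d_t\dot A_t$. Whether or not $A$ is integrable, it follows that
$$\frac d{dt}\operatorname{tr}(sF_t)=\bar\partial\partial|s|^2+2\operatorname{tr}(\partial_ts\wedge\bar\partial_ts). \tag{4.1}$$
Applying $i\Lambda$ and integrating in $t$,
$$\big\langle i\widehat F(e^s\cdot A)-i\widehat F(A),s\big\rangle=\tfrac12\triangle|s|^2+Q,\qquad Q:=\int_0^1|d_ts|^2dt\ \ge\ \big|d|s|\big|^2 . \tag{4.2}$$

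The next lemma reduces the construction of $s$ to a scalar problem. It uses the perturbed equation of Uhlenbeck and Yau [UY] with a variable coefficient. That equation was studied without integrability by de Bartolomeis and Tian [BT].

**Lemma 4.1.** *Let $A$ be any unitary connection on the trivial bundle over a flat complex torus. Let $u,v$ be smooth positive functions with $\triangle u+v\ge|\widehat F(A)|$. Then there is a smooth self-adjoint $s$ with*
$$|s|\le u,\qquad|\widehat F(e^s\cdot A)|\le v .$$

**Proof:** Put $w=v/u$. It suffices to solve
$$i\widehat F(e^s\cdot A)+ws=0. \tag{4.3}$$
For then (4.2) gives $\triangle|s|+w|s|\le|\widehat F(A)|\le\triangle u+wu$ wherever $s\ne0$. Hence $|s|-u$ has no positive maximum, and both bounds follow.

Fix the semi-connection $\bar\partial$ of $A$, and let $F_h$ be the curvature of the connection determined by $\bar\partial$ and a metric $h$. If $k$ is the given metric and $h=ke^{2s}$, then (4.3) becomes
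$$i\widehat F_h+\tfrac w2\log(k^{-1}h)=0. \tag{4.4}$$
Any metric $h_0$ solves this equation with $k$ replaced by $k_0=h_0\exp(2i\widehat F_{h_0}/w)$. Join $k_0$ to $k$ by a smooth path $k_\tau$ and use the continuity method.

At a solution, the linearisation in the direction $\dot h=h\xi$ is an operator on $h$-self-adjoint endomorphisms,
$$\mathcal L\xi=i\Lambda\bar\partial\partial_h\xi+\tfrac w2T\xi .$$
Here $T$ is algebraic. Take an $h$-orthonormal basis in which $k_\tau^{-1}h$ is diagonal with entries $e^{l_a}$, and put $x=l_a-l_b$. Then $T$ multiplies $\xi_{ab}$ by $x/(1-e^{-x})$. The even part of this function is $(x/2)\coth(x/2)\ge1$. Therefore
$$\operatorname{Re}\langle\mathcal L\xi,\xi\rangle\ge\tfrac14\triangle|\xi|^2+\tfrac w2|\xi|^2,\qquad\text{and so}\qquad\sup|\xi|_h\le\sup\big|\tfrac2w\mathcal L\xi\big|_h . \tag{4.5}$$
Since $\mathcal L$ is elliptic of index zero, it is invertible. The solution thus continues along a maximal path $h_\tau$.

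Put $\kappa=k_\tau^{-1}\dot k_\tau$. With $h$ fixed, the $\tau$-derivative of $\log(k_\tau^{-1}h)$ has entries $-\kappa_{ab}(x/2)/\sinh(x/2)$ in the basis above, where $\kappa_{ab}$ are the entries of $\kappa$ in the corresponding $k_\tau$-orthonormal basis. Its $h$-norm is therefore at most $|\kappa|_{k_\tau}$. By (4.5), $|h_\tau^{-1}\dot h_\tau|_{h_\tau}$ is uniformly bounded. So the metrics $h_\tau$ converge uniformly to a continuous metric at the end of the path, and in particular they are equicontinuous.

Equation (4.4) gives $|\triangle h_\tau|\le C(1+|dh_\tau|^2)$. Suppose that $\sup|dh_\tau|$ were unbounded, and rescale about maximum points so that this supremum is $1$, as in [Do]. A subsequence would converge in $C^1_{loc}$ to a non-constant limit, contradicting equicontinuity. Hence $h_\tau$ is bounded in $C^1$, and by elliptic estimates in every $C^m$. The path therefore extends to the whole parameter interval. ∎

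**Proposition 4.2.** *Let $q>2$, and let $A_j$ be connections on $B_1$ with $\limsup\|F_j\|_{L^q}\le\eta<\infty$ and $\|F_j^{0,2}\|\to0$. Then there are self-adjoint endomorphisms $s_j$ and smooth functions $u_j\ge|s_j|$ such that the curvatures $F'_j$ of $A'_j=e^{s_j}\cdot A_j$ satisfy*
$$\|F_j'^+\|_{L^2(B_1)}\to0,\qquad\limsup\big(\|u_j\|_{L^2_2(B_1)}+\|F'_j\|_{L^2(B_{1/2})}\big)\le C\eta ,$$
*with $C=C(n,r,q)$.*

**Proof:** Choose $M_j\to\infty$ so slowly that $e^{cM_j}\|F_j^{0,2}\|\to0$ for every $c$. Choose $\varphi_j\in C_c^\infty(B_1)$ with $0\le\varphi_j\le M_j$, within $1/j$ of $\min(|\widehat F_j|,M_j)$ in $L^2$. Since $q>2$,
$$\big\|(|\widehat F_j|-\varphi_j)_+\big\|\le M_j^{1-q/2}\|\widehat F_j\|_{L^q}^{q/2}+1/j\to0 .$$
Let $u_j$ be $1/j$ plus the Newtonian potential of $\varphi_j$. On $B_1$ it satisfies $\triangle u_j=\varphi_j$ and $0<u_j\le CM_j$, and $\limsup\|u_j\|_{L^2_2}\le C\eta$.

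Embed $\overline B_1$ isometrically in a flat torus. Extend $A_j$ and $u_j$ smoothly, keeping $u_j$ positive. Choose a smooth $v_j$ with
$$(|\widehat F_j|-\triangle u_j)_+<v_j\le(|\widehat F_j|-\triangle u_j)_++1/j .$$
Lemma 4.1 gives $s_j$ with $|s_j|\le u_j$ and $\widehat F'_j\to0$ in $L^2(B_1)$. By the choice of $M_j$, the $(0,2)$-curvature of $e^{ts_j}\cdot A_j$ tends to zero in $L^2(B_1)$, uniformly for $t\in[0,1]$. In particular $\|F_j'^+\|\to0$.

It remains to bound the energy. Drop the index $j$. Multiplying (4.2) by a cut-off function and integrating by parts gives
$$\int_{B_{3/4}}Q\le C\eta^2+o(1). \tag{4.6}$$
Let $\chi\in C_c^\infty(B_{3/4})$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$, and put $J(t)=\int\chi\operatorname{tr}(F_t\wedge F_t)\wedge\Omega$. Then $J'=-2\int d\chi\wedge\operatorname{tr}(\dot A_t\wedge F_t)\wedge\Omega$. Substitute
$$d\chi\wedge\dot A_t=-(\partial\chi-\bar\partial\chi)\wedge d_ts+2(\partial\chi\wedge\partial_ts-\bar\partial\chi\wedge\bar\partial_ts).$$
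Using the Bianchi identity and integrating the first term by parts,
$$J'(t)=4\int\bar\partial\partial\chi\wedge\operatorname{tr}(sF_t)\wedge\Omega-4\int\operatorname{tr}\big((\partial\chi\wedge\partial_ts-\bar\partial\chi\wedge\bar\partial_ts)\wedge F_t\big)\wedge\Omega .$$
Only $F_t^{0,2}$ and $F_t^{2,0}$ contribute to the second term. By (4.6), its integral over $t\in[0,1]$ is $o(1)$.

In the first term, (4.1) gives $\operatorname{tr}(sF_t)=\operatorname{tr}(sF_0)+t\,\bar\partial\partial|s|^2+O(Q)$. The middle summand contributes zero by Stokes' theorem, and the other two contribute at most $C\eta^2+o(1)$. Hence $J(1)\le J(0)+C\eta^2+o(1)$. Applying (1.2) at $t=0$ and $t=1$ completes the proof. ∎

## §5. The limit sheaf.

Fix $q>2$. If $\sigma'$ is a frame and $\sigma=e^{-s}\sigma'$, then
$$\sigma^{-1}\bar\partial_A\sigma=\sigma'^{-1}\bar\partial_{e^s\cdot A}\,\sigma' . \tag{5.1}$$
The two preceding sections therefore combine to give a stable form of the Koszul-Malgrange theorem.

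**Corollary 5.1.** *There exist $\eta_0,C_0>0$, depending on $n,r,q$, with the following property. For each $\delta>0$ there is an $\epsilon(\delta)>0$ such that every connection on $B_1$ with $\|F\|_{L^q}\le\eta_0$ and $\|F^{0,2}\|\le\epsilon(\delta)$ has a smooth frame $\sigma$ on $B_{1/8}$ satisfying*
$$\|\sigma^{-1}\bar\partial_A\sigma\|\le\delta,\qquad|\sigma^{\pm1}|_{op}\le e^u,\qquad\|u\|_{L^2_2}\le C_0$$
*for some smooth $u\ge0$.*

**Proof:** Suppose that for some $\delta$ there is a sequence of counterexamples with $\|F_j^{0,2}\|\to0$. Apply Proposition 4.2. If $\eta_0$ is small, Proposition 3.3 applies to $A_j'$ on the rescaled ball $B_{1/2}$, giving frames $\sigma'_j$. By (5.1), the frames $e^{-s_j}\sigma_j'$ have the required properties for large $j$, with $u=u_j+\log2$. ∎

Such a frame will be called a *$\delta$-frame*. The term is also used on $\frac18B$ for any coordinate ball $B$, after rescaling $B$ to $B_1$.

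**Proposition 5.2.** *Let $(E_j,A_j)$ be bundles of rank $r$ on $X$, with $F_j$ bounded in $L^q$ and $F_j^{0,2}\to0$ in $L^2$. After passing to a subsequence, there is a reflexive sheaf $\mathcal E$ on $X$ with the following property. Suppose that a further subsequence has asymptotically holomorphic frames on finitely many open sets $U_\alpha$, with transition matrices converging almost everywhere to a cocycle $(t_{\alpha\beta})$. Then the restriction of $\mathcal E$ to $\bigcup U_\alpha$ is isomorphic to the holomorphic bundle defined by this cocycle.*

**Proof:** Choose finitely many coordinate balls whose halves cover $X$. Identify one of them with $B_1$ and apply Proposition 4.2, which needs no smallness assumption. It can be assumed that $|F'_j|^2dV$ converges weakly to a finite measure $\mu$ on $B_{1/2}$.

Let $\Sigma\subset B_{1/2}$ be the complement of the union of the balls $\frac14B$, where $B\Subset B_{1/2}$ has radius $\rho$ and $\mu(\overline B)\le\eta_1^2\rho^{2n-4}$. Then $\Sigma$ is relatively closed. Every small ball centred on $\Sigma$ violates the inequality, so the Vitali covering lemma shows that $\Sigma$ has finite $(2n-4)$-dimensional Hausdorff measure.

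Countably many of these balls $\frac14B$ cover $B_{1/2}\setminus\Sigma$. On each of them Proposition 3.3 gives frames $\sigma'_j$ for $A_j'$. By (5.1), $e^{-s_j}\sigma_j'$ is an asymptotically holomorphic frame for $A_j$. Do this for each of the finitely many coordinate balls and take a diagonal subsequence. By Lemma 2.2, all these frames together define a holomorphic bundle $V$ on an open set $X_0\subseteq X$ containing each $B_{1/2}\setminus\Sigma$.

Two frames arising from the same coordinate ball involve the same $s_j$. Their transition matrices therefore satisfy $t_j^*ht_j=h'$, where $h,h'$ are the metrics of Proposition 3.3. These metrics thus define a metric on $V$ over $B_{1/2}\setminus\Sigma$, with $|F_h|^2dV\le\mu$. By (b), this bundle extends reflexively over $B_{1/2}$. By (c), the local extensions glue to a reflexive sheaf $\mathcal E$ on $X$ extending $V$.

Given further frames as in the statement, add them to the collection and apply Lemma 2.2 again. This identifies their bundle with $V$ over $X_0\cap\bigcup U_\alpha$. By (c) the isomorphism extends over $\bigcup U_\alpha$. ∎

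## §6. Comparison of topological types.

Almost everywhere convergence of transition matrices carries no topological information by itself. To compare $E_j$ with $\mathcal E$, frames will be used at every scale between $1$ and the scale at which $A_j$ looks flat. The essential point is that a generic skeleton meets a bounded number of balls on which Corollary 5.1 does not apply, counting all scales together. The use of generic skeleta follows White's treatment of Sobolev maps [W2].

Fix $2<q<p$ and a finite atlas of $X$. For some $i_0\ge0$ and each $i\ge i_0$, choose a finite family $\mathcal B_i$ of coordinate balls of radius $2^{-i}$, contained in fixed compact parts of the charts. Choose them so that the balls $\frac1{32}B$, $B\in\mathcal B_i$, cover $X$, and so that the multiplicity of $\mathcal B_i$ is bounded independently of $i$. Let $\mathcal B=\bigcup\mathcal B_i$. For a $2$-form $f$ and a ball $B$ of radius $\rho_B$, put
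$$[f]_{s,B}=\Big(\rho_B^{2s-2n}\int_B|f|^s\Big)^{1/s},$$
computed in the coordinates of $B$. This is the $L^s$ norm of $f$ after $B$ is rescaled to $B_1$.

**Lemma 6.1.** *For $1\le s<p$ and $\theta>0$,*
$$\sum_{B\in\mathcal B,\ [f]_{s,B}>\theta}\rho_B^{2n-2p}\le C\theta^{-p}\int_X|f|^p,$$
*where $C$ is independent of $f$ and $\theta$.*

**Proof:** For a small constant $c$, the set where $|f|\le c\theta\rho_B^{-2}$ contributes at most $\theta^s/2$ to $[f]^s_{s,B}$. Each ball in the sum therefore satisfies
$$\rho_B^{2n-2p}\le C\theta^{-s}\rho_B^{-2(p-s)}\int_{B\cap\{|f|>c\theta\rho_B^{-2}\}}|f|^s .$$
At a given point, the sum of $\rho^{-2(p-s)}$ over dyadic $\rho$ with $\rho^{-2}<|f|/c\theta$ is at most $C(|f|/\theta)^{p-s}$. The bounded multiplicity of each $\mathcal B_i$ gives the result. ∎

Suppose now that Theorem 1 is false. Then there are bundles $(E_j,A_j)$ of rank $r$ with $\|F_j\|_{L^p}\le R$ and $\|F_j^{0,2}\|_{L^p}\to0$, none of which satisfies its conclusion. Pass to the subsequence of Proposition 5.2 and let $\mathcal E$ be the limit sheaf.

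Put $\epsilon_j=\|F_j^{0,2}\|_{L^p}^{1/2}+1/j$. Call $B\in\mathcal B$ *$j$-good* if
$$[F_j]_{q,B}\le\eta_0\quad\text{and}\quad[F_j^{0,2}]_{2,B}\le\epsilon_j,$$
and *$j$-bad* otherwise. Lemma 6.1, applied to $F_j$ and to $F_j^{0,2}$, gives
$$\sum_{B\ j\text{-bad}}\rho_B^{2n-2p}\le C, \tag{6.1}$$
with $C$ independent of $j$.

By Corollary 5.1 there are positive numbers $\delta_j\to0$ such that, for large $j$, each $j$-good ball has a $\delta_j$-frame $\sigma_B$ on $\frac18B$. For fixed $j$ the connection $A_j$ is smooth. So all sufficiently small balls are $j$-good, and their radial frames are $\delta_j$-frames with $u=0$. On all sufficiently small balls, take $\sigma_B$ to be the radial frame.

**Lemma 6.2.** *The set $S$ where $\mathcal E$ is not locally free has complex codimension greater than $p$.*

**Proof:** If $B$ is $j$-good for infinitely many $j$, the frames $\sigma_B$ form an asymptotically holomorphic frame along a subsequence. By Proposition 5.2, $\mathcal E$ is then locally free on $\frac18B$. Hence any $B$ for which $\frac1{32}B$ meets $S$ is $j$-bad for all large $j$. By (6.1), the sum of $\rho_B^{2n-2p}$ over these balls is finite.

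If $S$ has a component of dimension $d$, each $\mathcal B_i$ contains at least $c\,2^{2di}$ such balls. They contribute at least $c\,2^{2i(d-n+p)}$ to the sum. Convergence forces $d<n-p$. ∎

Let $Y$ be the skeleton of dimension $\ell=\min(\lfloor2p\rfloor,2n)$ of a smooth triangulation of $X$.

**Lemma 6.3.** *There is an integer $N$ such that for every $j$, some image $Y_j$ of $Y$ under a diffeomorphism isotopic to the identity meets at most $N$ $j$-bad balls.*

**Proof:** Choose finitely many vector fields spanning each tangent space of $X$. Composing their flows gives diffeomorphisms $\phi_v$, with $v$ in a small closed Euclidean ball, such that $v\mapsto\phi_v(x)$ is a submersion for every $x$. The set $Y$ is covered by $C\rho^{-\ell}$ balls of radius $\rho$. Hence the set of $v$ for which $\phi_v(Y)$ meets a given ball of radius $\rho\le1$ has measure at most $C\rho^{2n-\ell}\le C\rho^{2n-2p}$. By (6.1), the mean over $v$ of the number of $j$-bad balls meeting $\phi_v(Y)$ is bounded independently of $j$. ∎

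Let $\mathcal G_i$, which depends on $j$, be the set of $j$-good balls in $\mathcal B_i\cup\dots\cup\mathcal B_{i+N}$. A point of $Y_j$ lies in $\frac1{32}B$ for some $B$ in each of these $N+1$ families, and at least one of those balls is good. Therefore
$$Y_j\subseteq\bigcup_{B\in\mathcal G_i}\tfrac1{32}B\qquad\text{for every }i\ge i_0. \tag{6.2}$$

**Lemma 6.4.** *There are a constant $C_1$ and positive numbers $\kappa_j\to0$ with the following property. Let $B,B'$ be $j$-good balls whose radii differ by a factor at most $2^{N+1}$, with $\frac1{32}B\cap\frac1{32}B'\neq\emptyset$. Then there is a holomorphic matrix function $t_{BB'}$ on $\frac1{16}B\cap\frac1{16}B'$ such that $|t_{BB'}|\le C_1$ and*
$$|\sigma_B^{-1}\sigma_{B'}-t_{BB'}|\le\kappa_j$$
*outside a set of measure at most $\kappa_j\rho_B^{2n}$.*

**Proof:** Consider any sequence of such pairs with $j\to\infty$, and rescale $B$ to $B_1$. The rescaled coordinate changes have uniformly bounded derivatives, so they converge along a subsequence. Both frames are then asymptotically holomorphic on the limit of $\frac18B\cap\frac18B'$. This open set eventually contains a neighbourhood of $\frac1{16}B\cap\frac1{16}B'$ whose width depends only on $X$ and $N$.

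By Lemma 2.2, a subsequence of $\sigma_B^{-1}\sigma_{B'}$ converges almost everywhere to a holomorphic map. By (2.1), this map is bounded on the smaller set by a constant $C_1$ depending only on $X,N,r$ and $C_0$. Thus for this $C_1$ and any fixed $\kappa>0$, there is no sequence of pairs violating the conclusion with $\kappa$ in place of $\kappa_j$. ∎

**Proof of Theorem 1:** Let $B,B',B''\in\mathcal G_i\cup\mathcal G_{i+1}$, and let $x$ lie in $\frac1{32}B\cap\frac1{32}B'\cap\frac1{32}B''$. On a ball about $x$ of radius comparable with $\rho_B$, the function $t_{BB'}t_{B'B''}-t_{BB''}$ is holomorphic and bounded. By Lemma 6.4 it is $O(\kappa_j)$ outside a set of relative measure $O(\kappa_j)$. The mean value property gives
$$|t_{BB'}t_{B'B''}-t_{BB''}|(x)\le C\kappa_j, \tag{6.3}$$
with $C$ independent of $i$ and $j$.

An approximate cocycle of this kind determines a bundle, by a construction familiar from almost flat bundles [CGM]. Choose continuous functions $\chi_B\ge0$ on $Y_j$, for $B\in\mathcal G_i\cup\mathcal G_{i+1}$, supported in $\frac1{32}B$ and with $\sum\chi_B^2=1$. Form the block matrix
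$$P=\big(\chi_B\,t_{BB'}\,\chi_{B'}\big)_{B,B'} .$$
At each point a bounded number of blocks are non-zero. By (6.3), $|P^2-P|_{op}<1/4$ for large $j$, uniformly in $i$ and in the functions $\chi_B$. So $P$ has no eigenvalue with real part $1/2$. The generalised eigenspaces with real part greater than $1/2$ form a vector bundle on $Y_j$.

Convex interpolation of the functions $\chi_B^2$ shows that the isomorphism class of this bundle does not depend on them. By (6.2) they may be chosen to involve only $\mathcal G_i$; call the resulting bundle $V_i$. They may equally be chosen to involve only $\mathcal G_{i+1}$. Hence for every large $j$,
$$V_{i_0}\simeq V_{i_0+1}\simeq V_{i_0+2}\simeq\cdots. \tag{6.4}$$
For an exact cocycle, $P$ is a projection onto the bundle defined by that cocycle. Linear interpolation then shows that if the $t_{BB'}$ are uniformly close to an exact cocycle on the overlaps, $V_i$ is the bundle it defines. The closeness required is independent of $i$ and $j$. This identifies both ends of (6.4).

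*Small scales.* Fix a large $j$ and let $i\to\infty$. The frames $\sigma_B$ are eventually radial, and the oscillation of $\sigma_B^{-1}\sigma_{B'}$ tends to zero. The mean value argument used for (6.3) shows that $t_{BB'}$ is then within $C\kappa_j$ of the exact cocycle $\sigma_B^{-1}\sigma_{B'}$ on $\frac1{32}B\cap\frac1{32}B'$. Thus $V_i\simeq E_j|_{Y_j}$ for large $i$.

*Large scales.* Pass to a subsequence along which the finite set $\mathcal G_{i_0}$ is independent of $j$. The frames $\sigma_B$, $B\in\mathcal G_{i_0}$, are asymptotically holomorphic. By Lemma 2.2 and Proposition 5.2, their transition matrices converge almost everywhere, along a further subsequence, to a cocycle defining $\mathcal E$ on $\bigcup\frac18B$. This set contains $Y_j$, so $Y_j$ misses $S$. The bounded holomorphic functions $t_{BB'}$ converge to the same cocycle in measure, hence uniformly on $\frac1{32}B\cap\frac1{32}B'$. Thus $V_{i_0}\simeq\mathcal E|_{Y_j}$ for large $j$.

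It follows that $E_j|_{Y_j}\simeq\mathcal E|_{Y_j}$ for large $j$ in the subsequence. Restriction to the $\ell$-skeleton is injective on integral cohomology in degrees at most $\ell$, so the Chern classes agree for $k\le p$. Together with Lemma 6.2, this contradicts the choice of the bundles $E_j$. ∎

## §7. The converse and its consequences.

Above the dimension in Theorem 1, the topology of a bundle can be changed at arbitrarily small cost. The construction is the one used by White [W1] for maps.

**Proposition 7.1.** *If $E$ is isomorphic over the $\ell$-skeleton to a holomorphic bundle $V$ on $X$, then $E$ is $p$-almost holomorphic whenever $2\le 2p<\ell+1$.*

**Proof:** It can be assumed that $\ell<2n$. By Narasimhan and Ramanan [NR], a Chern connection on $V$ is the pull-back of the universal connection under a smooth map $f_V$ to a large Grassmannian. By homotopy extension, $E$ has a smooth classifying map $f_E$ equal to $f_V$ on the $\ell$-skeleton $Y$.

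In the barycentric subdivision, every point is a join $(1-\tau)z+\tau y$, with $y\in Y$ and $z$ in the dual skeleton of dimension $2n-\ell-1$. For small $t$, let $\psi:[0,1]\to[0,1]$ be the piecewise linear function with values $0,1,t,1$ at $0,t/2,t,1$. Define $f_t$ at $(1-\tau)z+\tau y$ by evaluating at $(1-\psi(\tau))z+\psi(\tau)y$ the map $f_E$ if $\tau\le t/2$, and the map $f_V$ if $\tau\ge t/2$.

The map $f_t$ equals $f_V$ where $\tau\ge t$ and has Lipschitz constant $O(1/t)$. Deforming $\psi$ to $1$ on $[t/2,1]$ shows that $f_t$ is homotopic to $f_E$. Smooth it inside $\{\tau<2t\}$, keeping the Lipschitz constant $O(1/t)$.

The pulled-back connection on $E$ agrees with the Chern connection of $V$ outside $\{\tau<2t\}$. That set has volume $O(t^{\ell+1})$, and the curvature on it is $O(t^{-2})$. Its contribution to $\int|F|^p$ is $O(t^{\ell+1-2p})$, which tends to zero. ∎

**Proof of Theorem 2:** For $p=n\ge3$, the set $S$ in Theorem 1 is empty and $Y=X$. This proves the first statement.

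For the second, let $X$ be a K3 surface with trivial Picard group, and let $E$ be the $SU(2)$-bundle with $c_2=1$. Graft a cut-off instanton of charge one onto the trivial connection, and let its scale tend to zero. The energy remains bounded and the self-dual curvature tends to zero in $L^2$. So $E$ is $2$-almost holomorphic.

Suppose that $E$ had a holomorphic structure $\mathcal E$. Then $\mathcal E\simeq\mathcal E^*$ and $\chi(\mathcal E)=3$, so Serre duality gives a non-zero section. Since $X$ has no curves and $c_2=1$, this section gives an extension $0\to\mathcal O\to\mathcal E\to\mathcal I_x\to0$ for some point $x$. But $\operatorname{Ext}^1(\mathcal I_x,\mathcal O)=H^1(X,\mathcal I_x)^*=0$, so $\mathcal E$ is not locally free, a contradiction. Reflexive sheaves on a surface are locally free, so the conclusion of Theorem 1 also fails for $p=2$. ∎

**Proof of Theorem 3:** By cellular approximation, agreement over the $2k$-skeleton does not depend on the triangulation. Suppose that $E\oplus W$ is $p$-almost holomorphic. Theorem 1 gives $[E]=[\mathcal E]-[W]$ over the $2k$-skeleton. Since $X$ is projective, $\mathcal E$ has a finite locally free resolution, so this class is algebraic.

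Conversely, suppose that $[E]=[V]-[W]$ over the $2k$-skeleton, with $V,W$ holomorphic. Since $\widetilde K(S^{2k+1})=0$, the equality also holds over the $(2k+1)$-skeleton. After adding a trivial bundle to both $V$ and $W$, there is an isomorphism $E\oplus W\simeq V$ over that skeleton. As $2p<2k+2$, Proposition 7.1 applies. ∎

**Proof of Theorem 4:** Let $k\le p$. Chern characters of coherent sheaves on $X$ are algebraic, so Theorem 1 shows that $\mathcal H_p^k$ consists of algebraic classes. Conversely, the class of a subvariety $Z$ of codimension $k$ is $ch_k(\mathcal O_Z)$. A locally free resolution expresses it in terms of holomorphic bundles.

Let $k>p$ and $\gamma\in H^{2k}(X,\mathbb Q)$. The Chern character is a rational isomorphism, so there is a smooth bundle $E$ with $ch(E)=\operatorname{rk}E+m\gamma$ for some positive integer $m$. The reduced class of $E$ is torsion over the $(2k-1)$-skeleton. After replacing $E$ by a multiple and adding a trivial bundle, it is trivial there. Since $2p<2k$, Proposition 7.1 shows that it is $p$-almost holomorphic. ∎

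## §8. Conclusion.

**1.** The restriction imposed by Theorem 1 is strictly stronger than the Hodge condition. Voisin [V] found a complex $4$-torus with non-zero Hodge classes in degree $4$ on which every coherent sheaf has $c_2=0$. A smooth bundle whose second Chern class is such a class is not $p$-almost holomorphic for any $p>2$. On projective manifolds the theorem gives algebraicity in integral cohomology, so it is also sensitive to the torsion obstructions of [AH].

**2.** The assumption $p>2$ enters twice. It makes $|\widehat F|^2$ uniformly integrable in Proposition 4.2, and it leaves room for the smaller exponents in Lemma 6.1. For $p=2$, the example in §7 shows that any correct statement must allow a cycle of codimension two in addition to the sheaf. That case is not treated here.

**3.** The number $\epsilon$ in Theorem 1 is obtained by compactness, and the proof gives no estimate of its dependence on $R$ or on the rank. Such an estimate would be needed to apply the theorem to a construction in which $R$ grows as $F^{0,2}$ decreases.

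**4.** On a non-projective manifold, Proposition 7.1 is a converse to Theorem 1 only when the sheaf is locally free. A complete converse would require a description of the reflexive sheaves that occur as limits.
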